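\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}
\setlist[1]{wide}
\setlist[enumerate]{label=\rm(\arabic*)}

\newcommand{\p}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\renewcommand{\k}{\mathbf k}
\newcommand{\K}{\mathbf K}
\renewcommand{\L}{\mathbf L}
\newcommand{\F}{\mathbf F}
\newcommand{\Ol}{\mathcal O}
\newcommand{\Cl}{\mathcal C}
\newcommand{\Jl}{\mathcal J}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Wl}{\mathcal W}
\newcommand{\af}{\mathfrak a}
\newcommand{\mf}{\mathfrak m}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
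\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ch}{ch}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Free quotients of Cremona groups over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cremona groups; free products; Severi--Brauer surfaces; quartic symmetroids; Frobenius trace}
\subjclass[2020]{14E07, 14E05, 14G17, 14J45, 20E06}

\begin{document}

\begin{abstract}
We determine the quotients of the Cremona group $\Bir_\k(\p^n)$, for every field $\k$ of any characteristic and every $n\ge3$: each group of cardinality at most that of $\Bir_\k(\p^n)$ occurs. More precisely, $\Bir_\k(\p^n)$ has a free factor which is a free group of the largest possible rank. In particular it is never generated by elements of finite order. The same holds for the birational transformations of any fibration in non-trivial Severi--Brauer surfaces over a smooth projective base of positive dimension.
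\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Higher rank Cremona groups}

Let $\k$ be a field, and let $\Bir_\k(\p^n)$ be the Cremona group of rank $n$ over $\k$. The search for its normal subgroups goes back to Enriques. In rank $2$ they were found by S.~Cantat and S.~Lamy over algebraically closed fields \cite{CL}, and by A.~Lonjou over all fields \cite{Lonjou}.

For $n\ge3$ and $\k\subseteq\C$, J.~Blanc, S.~Lamy and S.~Zimmermann constructed surjections from $\Bir_\k(\p^n)$ onto a direct sum, and onto a free product, of $|\k|$ copies of $\Z/2$ \cite[Theorems A and E]{BLZ}. Further quotients generated by involutions were found for $\Bir_\C(\p^3)$ in \cite{BY} and in \cite{Zikas}, where this group is shown to be a free product. Then J.~Blanc, J.~Schneider and E.~Yasinsky proved that for $n\ge4$ the group $\Bir_\C(\p^n)$ surjects onto the free group on the set $\C$ \cite[Theorem A]{BSY}. These proofs rest on the Sarkisov programme in characteristic zero.

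A different method, due to H.-Y.~Lin and E.~Shinder, counts exceptional divisors \cite{LS,LS2}; see also \cite{GLU}. It gives free abelian quotients, for instance when $n\ge3$ over a number field, when $n\ge4$ in characteristic zero, and when $n\ge5$ over any infinite field. Their invariant vanishes on $\Bir_\C(\p^3)$.

\subsection{Normal subgroups and quotients}

Our main result has no assumption on the field and covers all ranks $n\ge 3$.

\begin{maintheorem}\label{thm:A}
For each field $\k$ and each $n\ge3$, there is a free product decomposition
\[\Bir_\k(\p^n)=G_0*F,\]
where $F$ is a free group of rank $\max\{|\k|,\aleph_0\}=|\Bir_\k(\p^n)|$. In particular, a group is a quotient of $\Bir_\k(\p^n)$ if and only if its cardinality is at most $\max\{|\k|,\aleph_0\}$.
\end{maintheorem}

The bound $n\ge3$ is optimal, since over a perfect field $\Bir_\k(\p^2)$ is generated by involutions \cite{LaS}. Theorem~\ref{thm:A} yields all the abstract quotients mentioned above, but through different homomorphisms. For instance, the birational dilatations detected in \cite[Theorem A]{BLZ} are products of two involutions, so they have trivial image in $F$.

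Theorem~\ref{thm:A} follows from two constructions. The first one covers all fields when $n\ge4$, and finite fields when $n=3$.

\begin{maintheorem}\label{thm:B}
Let $V$ be a smooth projective variety of positive dimension over a field $\k$, and let $X\to V$ be a morphism of varieties whose generic fibre is a non-trivial Severi--Brauer surface. Then $\Bir_\k(X)$ has a free factor which is free of rank $\max\{|\k|,\aleph_0\}$.

The same conclusion holds for $X=B\times\p^3$, where $B$ is a smooth projective variety, as soon as $\dim B>0$ or $\k$ is finite.
\end{maintheorem}

A threefold over an algebraically closed field carries no such fibration, by Tsen's theorem. The second construction fills this gap, in every characteristic.

\begin{maintheorem}\label{thm:C}
Let $\k$ be an infinite field. Then $\Bir_\k(\p^3)$ contains $|\k|$ elements of degree $31$ that form a basis of a free group which is a free factor. Each one is given by the surfaces of degree $31$ having multiplicity $8$ along a curve of degree $14$ and geometric genus $5$ with nine triple points, lying on a quartic symmetroid.
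\end{maintheorem}

\subsection{Generators}

I.~Dolgachev asked whether the Cremona groups are generated by involutions (see \cite[\S1.1]{BSY}). By Theorem~\ref{thm:A} the answer is negative over every field and in every rank $n\ge3$. This and other consequences are collected in Section~\ref{sec:complements}.

\subsection{Overview of the strategy}

A Sarkisov link that occurs in no elementary relation produces a free factor. This principle is used for involutions in \cite{LZ,Zikas}, and to get infinite cyclic factors one needs links that are not equivalent to their inverses.

In positive characteristic and arbitrary dimension we have no Sarkisov programme at our disposal. Instead we attach to a link the hyperplane of linear systems that are proportional to the anticanonical class on its central model. If these hyperplanes are pairwise disjoint, they are the edges of a tree on which the group acts (Section~\ref{sec:walls}). Disjointness is a statement of Noether--Fano type, which can be checked on valuations.

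For Theorem~\ref{thm:B} we use the links centred at points of degree $6$ on a Severi--Brauer surface, an idea that we take from \cite{BSY}. The main step is Proposition~\ref{pro:twisted}, which plays the role that the boundedness of Fano varieties has in \cite{BLZ,BSY}. In the spirit of \cite{Sarkisov}, it says that a fibration which degenerates along a large divisor minimises degrees. Its proof uses the Frobenius trace as in the semipositivity theorems of Z.~Patakfalvi and S.~Ejiri \cite{Patakfalvi,Ejiri}, and E.~Viehweg's use of a determinant on a fibre product \cite{Viehweg}. Characteristic zero is reached by reduction modulo~$p$.

For Theorem~\ref{thm:C} the central model is a non $\Q$-factorial complete intersection of two sextics in $\p(1,2,2,2,3,3)$. The quasi-smooth members of this family are studied in \cite{Okada}, and we exclude maximal centres with test classes as in \cite{CPR}. The two remaining tasks are to show that the link ends on $\p^3$, and that no automorphism reverses it.

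\section{Preliminaries}

Varieties are geometrically integral. We fix the function field $\F$ of a variety $X$ of dimension $n$ over $\k$, and we identify $\Bir_\k(X)$ with $\Aut(\F/\k)$.

\subsection{Linear systems}

Let $\k\subseteq\K\subset\F$ be a subfield. A \emph{model over $\K$} is a normal projective $\K$-variety with function field $\F$. Its prime divisors are identified with valuations of $\F$.

A \emph{system} is a non-empty finite subset $M\subset\F^*$. It is \emph{generating} if the ratios of its elements generate $\F$ over $\k$. The product $MN$ of two systems is the set of products. On a model $Y$, the system $M$ spans a linear system without fixed component in $|M_Y|$, where
\[M_Y=-\sum_{w}\min_{f\in M}w(f)\cdot w,\qquad\text{so that}\quad (MN)_Y=M_Y+N_Y.\]
If $P$ is a model which is a Severi--Brauer variety (possibly trivial), we write $\deg_PM$ for the degree of $M_P$, computed in $P_{\overline\K}\simeq\p^d$.

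We denote by $\vol(M)$ the self-intersection $(M_Y)^d$ on a model over $\K$ where $M$ has no base point. It is at most $(M_Y)^d$ on any model where $M_Y$ is $\Q$-Cartier and nef. The Khovanskii--Teissier inequalities give $\vol(MN)^{1/d}\ge\vol(M)^{1/d}+\vol(N)^{1/d}$ in any characteristic \cite[\S1.6]{Laz}.

When $K_Y$ and $M_Y$ are $\Q$-Cartier and $w$ is a divisorial valuation of $\F/\K$, we write $k_w$ for the discrepancy of $w$ over $Y$, and $m_w(M)$ for the multiplicity along $w$ of the pull-back of the linear system. Canonical divisors are defined by dualising sheaves, so $k_w$ is the order of the Jacobian whenever both local rings are essentially smooth over $\k$. If $w$ is exceptional and its centre $x$ is a regular point, then
\begin{equation}\label{eq:mult}
m_w(M)\le k_w\mult_xM.
\end{equation}
Indeed $w$ is reached by blowing up its successive centres. Each step has discrepancy at least $1$, and the multiplicities do not increase.

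\subsection{Differential forms}

In this subsection $\k$ is perfect. In characteristic $p>0$, the Cartier operator $\Cl$ on $\Omega^n_{\F/\k}$ satisfies $\Cl(f^p\eta)=f\Cl(\eta)$, and preserves the forms that are regular at a given divisorial valuation $w$. So $\ord_w\Cl(\eta)\ge\lfloor\ord_w(\eta)/p\rfloor$, which gives
\begin{equation}\label{eq:cartier}
\ord_w\Cl(\eta)+1\ge(\ord_w\eta+1)/p.
\end{equation}

\begin{lemma}\label{lem:log}
Let $\Delta$ be a smooth divisor on a smooth projective variety $V$, and let $\theta\in H^0(V,K_V+\Delta)$. Let $w$ be a discrete valuation of an extension of $\k(V)$, trivial on $\k$. Then $\theta$ is regular at $w$, unless the centre of $w$ on $V$ is a generic point of $\Delta$. In that case $\theta$ has at most a simple pole.
\end{lemma}

\begin{proof}
We may assume that the centre $x$ lies on $\Delta$. Near $x$, the form $\theta$ is a regular multiple of $d\log u_1\wedge du_2\wedge\dots\wedge du_m$, where $u_1$ is an equation of $\Delta$. A wedge product of logarithmic differentials has at most a simple pole at $w$. If $x$ has codimension at least $2$ we can choose $u_2$ vanishing at $x$, and then $du_2=u_2\,d\log u_2$ cancels the pole.
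\end{proof}

\subsection{Ideals on a smooth surface}

The next lemma is a special case of the multiplicity inequality of \cite{dFEM,TW}, and the proof is theirs.

\begin{lemma}\label{lem:ideal}
Let $\kappa$ be a field, and let $\af\subseteq\kappa[[x,y]]$ be an ideal containing two elements that generate an ideal $I$ of colength at most $3a^2$. Then for every sufficiently divisible $i$ and every $q>18ai$, we have $\af^{20i}\not\subseteq(x^q,y^q)$.
\end{lemma}

\begin{proof}
The colength of $I^{20}$ is at most $\binom{21}{2}\cdot3a^2=630a^2$. The same holds for its initial ideal with respect to a local monomial order, and hence for the area under the Newton polygon of this initial ideal. Any line through $(18a,18a)$ cuts off from the positive quadrant a region of area at least $648a^2$. So this point lies on or above the polygon. Hence for $i$ sufficiently divisible, $I^{20i}$ contains an element with initial monomial $(xy)^{18ai}$.
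\end{proof}

\section{Walls and trees}\label{sec:walls}

\subsection{Walls}

Let $P$ be a Severi--Brauer model of dimension $d$ over $\K$, and let $C\subset P$ be an irreducible closed subset of codimension $2$. Let $Z$ be a model over $\K$ whose prime divisors are those of $P$, together with the one obtained by blowing up the generic point of $C$. We put
\[b_Z(M)=\deg_PM-(d+1)\mult_CM.\]
This integer is additive in $M$, and $|b_Z(M)|\le d\deg_PM$. We say that $M$ \emph{lies on} $Z$ if it is generating and $b_Z(M)=0$. The last equality means that $M_Z\sim-aK_Z$, with $a=\deg_PM/(d+1)$. The two \emph{sides} of $Z$ are given by the sign of $b_Z$. As the class group of $Z$ has rank $2$, these notions depend only on the model $Z$.

\begin{definition}\label{def:wall}
The model $Z$ is a \emph{wall} if $-K_Z$ is $\Q$-Cartier and ample, and if $m_w(M)<ak_w$ for every system $M$ lying on $Z$ and every divisorial valuation $w$ of $\F/\K$ that is exceptional over $Z$. We then put $c_Z=(-K_Z)^d/(d+1)^d$.
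\end{definition}

\begin{lemma}\label{lem:NF}
Let $Z$ be a wall and $P'$ a Severi--Brauer model, both over $\K$.
\begin{enumerate}
\item\label{NF1} A system lying on $Z$ lies on no other wall over $\K$.
\item\label{NF2} If $M$ lies on $Z$, then $\deg_PM\le\deg_{P'}M$.
\item\label{NF3} Assume $c_Z<1$. Let $N$ be a system with $\vol(N)\ge c_Z(\deg_{P'}N)^d$, and let $M$ be a generating system without base point on $P'$. Then $N^iM^j$ does not lie on $Z$ for any $i\ge0$, $j>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M$ lie on $Z$, and let $Y$ be a model over $\K$. Then
\[aK_Y+M_Y\sim\sum(ak_w-m_w(M))\,w,\]
where $w$ runs over the prime divisors of $Y$, and $k_w$, $m_w$ are computed over $Z$. The right-hand side is effective, and it is zero only if all divisors of $Y$ are divisors of $Z$. Taking $Y=P'$ gives \ref{NF2}.

If $Y$ is a wall with $M_Y\sim-a'K_Y$ we get $a\le a'$, so $a=a'$ by symmetry. Then $Y$ and $Z$ have the same prime divisors, hence the same anticanonical ring. This gives \ref{NF1}.

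By \ref{NF2}, a system $M'$ lying on $Z$ satisfies $\vol(M')\le c_Z(\deg_{P'}M')^d$. In \ref{NF3} we have $\vol(M)=(\deg_{P'}M)^d>0$, so the Khovanskii--Teissier inequality gives the opposite strict inequality for $M'=N^iM^j$.
\end{proof}

\subsection{A criterion}

The \emph{segment} $[M,N]$ between two generating systems is the set of all $M^iN^j$ with $i,j\ge0$ and $i+j>0$. We parametrise it by $j/(i+j)$. If $M$ and $N$ are on opposite sides of a wall, then the wall meets the segment.

\begin{proposition}\label{pro:tree}
Let $G$ be a subgroup of $\Bir_\k(X)$, let $(Z_i)_{i\in I}$ be walls, and let $\Wl$ be the set of their translates by $G$. Assume the following.
\begin{enumerate}[label=\rm(T\arabic*)]
\item\label{T1} A system lies on at most one wall of $\Wl$.
\item\label{T2} There is a Severi--Brauer model $P_0$ such that $\deg_PM\le\deg_{P_0}M$ whenever $M$ lies on a wall of $\Wl$ obtained from $P$.
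\item\label{T3} If $gZ_i=Z_j$ with $g\in G$, then $i=j$ and $g=1$.
\item\label{T4} There are a generating system $M_0$ lying on no wall of $\Wl$, and elements $g_i\in G$, such that $M_0$ and $g_iM_0$ are on opposite sides of $Z_i$ and are joined by a chain of segments meeting no other wall of $\Wl$.
\end{enumerate}
Then the $g_i$ form a basis of a free group which is a free factor of $G$.
\end{proposition}

\begin{proof}
We first show that only finitely many walls meet a given segment $[M,N]$. Up to a common factor, the elements of $N$ are homogeneous polynomials over $\k$ in those of $M$, and conversely. So the ratio of $\deg_PM$ and $\deg_PN$ is bounded above and below independently of $P$. If a wall $Z$ meets the segment, one of these two degrees is bounded by \ref{T2}, hence both are. Thus the pair $(b_Z(M),b_Z(N))$ takes finitely many values. Two walls with the same pair meet the segment at a common point, so they are equal by \ref{T1}.

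Among the generating systems lying on no wall, we call \emph{chamber} a maximal subset on which each $b_Z$ has constant sign. Let $Z\in\Wl$. By \ref{T1}, for $Z'\ne Z$ the sign of $b_{Z'}$ is non-zero and constant on the systems lying on $Z$. Let $N$ lie on $Z$, and let $M$ be generating with $b_Z(M)\ne0$. By finiteness, $N^iM$ has these same signs for $i\gg0$. So there are exactly two chambers with these signs, one on each side of $Z$. We call them the \emph{ends} of $Z$.

We obtain a graph whose vertices are the chambers and whose edges are the walls. It is connected, because a segment between two chambers crosses finitely many walls, one at a time. It has no cycle, because the sign of $b_Z$ changes only along the edge $Z$. So it is a tree.

By \ref{T3}, $G$ acts freely on the set of unoriented edges, with orbits indexed by $I$. By \ref{T4}, the ends of $Z_i$ are the chamber $x_0$ of $M_0$ and the chamber $g_ix_0$. So the quotient graph has one vertex and one loop for each $i$, and $G$ is the free product of the stabiliser of $x_0$ and of the free group on the $g_i$ \cite[I.5.4]{Serre}.
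\end{proof}

\section{Severi--Brauer fibrations}\label{sec:SB}

\subsection{Cubic walls}\label{sec:cubic}

Let $P$ be a non-trivial Severi--Brauer surface over $\K$. We use the following classical facts (see \cite{BSY}). The degree of each closed point of $P$ is divisible by $3$. The surface $P$ is split by a cyclic cubic extension, and the three conjugates of a point over this extension are not collinear. The blow-up of a separable point of degree $3$ or $6$ in general position is a del Pezzo surface of Picard rank $2$, whose second contraction goes to the opposite surface $P^{\rm op}$. (The pull-backs of lines by the two contractions add up to a multiple of the canonical class, so the two Brauer classes are opposite.)

\begin{lemma}\label{lem:cubicwall}
The smooth cubic surface $S$ obtained by blowing up a separable point of degree $6$ in general position on $P$ is a wall, with $c_S=1/3$.
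\end{lemma}

\begin{proof}
Let $M$ lie on $S$. We blow up closed points $x_i$ until $M$ has no base point and the given valuation $w$ is a divisor. If $m_i$ are the successive multiplicities, then $0<\vol(M)=3a^2-\sum m_i^2\deg x_i$. As $\deg x_i\ge3$, we get $m_i<a$ for all $i$. Hence $ak_w-m_w(M)=\sum(a-m_i)\,w(E_i)>0$, where $E_i$ is the total transform of the $i$-th exceptional curve.
\end{proof}

Let $S$ be any smooth cubic surface over a field. Over the algebraic closure, each ordered set of six disjoint lines is contracted to points $p_1,\dots,p_6\in\p^2$. Writing $[ijk]=\det(p_i,p_j,p_k)$, it gives a cross-ratio
\[\lambda=\frac{[123]\,[145]}{[124]\,[135]}.\]
We put $\chi_S(t)=\prod(t-\lambda)$, the product running over all these ordered sets. This monic polynomial is defined over the ground field. Its coefficients are regular functions on the open subscheme $\mathcal H\subset\p^{19}_\Z$ of smooth cubics.

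By a \emph{product formula} on a field $\L$ we mean a family of real valuations $w$, with weights $\deg w>0$, such that for each $c\in\L^*$ almost all $w(c)$ vanish and $\sum\deg w\cdot w(c)=0$. The height of a projective point is then $\hgt(c)=-\sum_w\deg w\cdot\min_iw(c_i)\ge0$. The scheme $\mathcal H$ is covered by finitely many open sets on which the vector of coefficients of $\chi_S$ is given by homogeneous integer polynomials. So there is an absolute constant $C_0$ such that a smooth cubic over $\L$ with coefficients $c$ satisfies
\begin{equation}\label{eq:height}
\hgt(\chi_S)\le C_0\hgt(c).
\end{equation}

\subsection{Slopes and the Frobenius trace}

Let $\L$ be a perfect field of characteristic $p$ with a product formula. Let $Z$ be a smooth Frobenius split Fano variety over $\L$, and put $R_j=H^0(Z,-jK_Z)$. The trace of Frobenius gives additive maps $T\colon R_{pj-1}\to R_{j-1}$ with $T(c^p\sigma)=cT(\sigma)$. They are surjective because $Z$ is split.

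A family of functions $\rho_w\colon R_j\to\R\cup\{+\infty\}$, $j\ge0$, is \emph{admissible} if $\rho_w(1)=0$, if for each $\sigma$ we have $\rho_w(\sigma)\ge0$ for almost all $w$, and if
\begin{align*}
\rho_w(\sigma+\sigma')&\ge\min\{\rho_w(\sigma),\rho_w(\sigma')\},&\rho_w(c\sigma)&=w(c)+\rho_w(\sigma),\\
\rho_w(\sigma\sigma')&\ge\rho_w(\sigma)+\rho_w(\sigma'),&\rho_w(T\sigma)&\ge\rho_w(\sigma)/p.
\end{align*}
For a finite set $\Xi\subset R_j$ we put $\deg\Xi=\sum_w\deg w\cdot\min_{\sigma\in\Xi}\rho_w(\sigma)$. We denote by $d_j$ the supremum of $\deg\Xi$ over the finite sets spanning $R_j$. For large $i,j$ we have $R_iR_j=R_{i+j}$, hence $d_{i+j}\ge d_i+d_j$. So $d_j/j$ has a limit $\mu(Z)>-\infty$, and $d_j\le j\mu(Z)$ for large $j$.

\begin{lemma}\label{lem:slope}
In this situation the following hold.
\begin{enumerate}
\item\label{slope1} We have $\mu(Z)\le0$ and $d_1\ge2\mu(Z)$.
\item\label{slope2} Let $\Xi\subset R_a$ be finite with base ideal $\af$. Let $b\ge1$ and $q=p^e>1$ be such that $\af^b\not\subseteq\mf_z^{[q]}$ at each geometric point $z$. Then
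\[\frac b{q-1}\deg\Xi\le\Bigl(\frac{ab}{q-1}-1\Bigr)\mu(Z).\]
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{slope1}. The map $T^e$ sends a spanning set of $R_{q(j+1)-1}$ to one of $R_j$. So $d_j\ge d_{q(j+1)-1}/q$, and in the limit $d_j\ge(j+1)\mu(Z)$. We take $j=0$ and $j=1$, noting that $d_0=0$ by the product formula.

\ref{slope2}. The assumption says that the trace $F^e_*(\af^b\omega_Z)\to\omega_Z$ is surjective. By Serre vanishing, for all large $j$ the set $T^e(\Xi^bR_{j'})$ spans $R_j$, where $j'=q(j+1)-1-ab$. So $d_j\ge(b\deg\Xi+d_{j'})/q$, and in particular $\deg\Xi$ is finite. With $c=\frac b{q-1}\deg\Xi$ and $\tau=\frac{ab}{q-1}$, this reads
\[d_j-c\ge(d_{j'}-c)/q,\qquad j'+1-\tau=q(j+1-\tau).\]
By iterating we obtain $d_j-c\ge(j+1-\tau)\mu(Z)$. We conclude with $d_j\le j\mu(Z)$.
\end{proof}

\subsection{Twisted walls}

\begin{definition}
A cubic wall $S$ over $\K$ is \emph{$N$-twisted} if there are a smooth projective model $V$ of $\K/\k$, a very ample divisor $H$ on $V$ with $|K_V+H|\ne\emptyset$, and a smooth divisor $\Delta\in|NH|$, such that along each component of $\Delta$ some coefficient of $\chi_S$ has a pole.
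\end{definition}

\begin{proposition}\label{pro:twisted}
There is an absolute constant $N_0$ with the following property. Let $n\ge3$, and let $S$ be an $N$-twisted cubic wall over $\K$, with $N\ge N_0$. Let $P'$ be a two-dimensional Severi--Brauer model over a subfield $\K'\ne\K$. If $M$ lies on $S$, with $M_S\sim-aK_S$, then $3a<\deg_{P'}M$.
\end{proposition}

\begin{proof}
We assume that $\deg_{P'}M\le3a$, and we bound $N$. Put $m=n-2$. We take $H$ effective and fix a non-zero $m$-form $\theta\in H^0(V,K_V+H)$. The wedge product with $\theta$ identifies $\Omega^2_{\F/\K}$ with $\Omega^n_{\F/\k}$. So each $\sigma\in H^0(S,-jK_S)$ is a rational section of $-jK_{P'}$, and has an order $\ord_w\sigma$ along each prime divisor $w$ of $P'$. We say that $w$ is \emph{horizontal} if it is trivial on $\K$, and \emph{vertical} otherwise. We give it its degree on $P'$ as a weight.

The system $M$ corresponds to a finite set $\Xi\subset H^0(S,-aK_S)$ with finite base locus. We have
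\begin{equation}\label{eq:total}
\sum_w\deg w\cdot\min_{\sigma\in\Xi}\ord_w\sigma=3a-\deg_{P'}M\ge0,
\end{equation}
and since $S$ is a wall,
\begin{equation}\label{eq:hor}
\min_{\sigma\in\Xi}\ord_w\sigma=m_w(M)-ak_w\le0\qquad\text{for $w$ horizontal.}
\end{equation}
This is the only use of the fact that $S$ is a wall.

\smallskip\noindent\emph{Step 1: reductions.}
The twisting condition, \eqref{eq:total} and \eqref{eq:hor} persist over $\overline\k$, so we take $\k$ algebraically closed. Both $\K$ and $\K'$ are algebraically closed in $\F$, so $\K\ne\K'$ means that $\K\K'$ has transcendence degree greater than $m$. Condition \eqref{eq:hor} says that the positive part of a certain divisor on $P'$ is supported on the zeros of finitely many non-zero elements of $\K$. In characteristic zero, all the data and all these conditions therefore spread out over a finitely generated ring, and hold at a general closed point. So we may assume that $\k$ has characteristic $p>0$.

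Let $\L$ be the perfect closure of $\K$. The vertical $w$ give a product formula on $\K$, hence on $\L$. From now on sums run over the vertical $w$. Let $w(H)$ be the valuation of a local equation of $H$, and put $h=\sum\deg w\cdot w(H)$. This is the height of the point with coordinates in $\K$ given by a basis of $H^0(V,H)$. As $\K\not\subseteq\K'$, we have $h>0$.

The only smooth cubic surface that is not Frobenius split is the Fermat cubic in characteristic $2$ (\cite[Example 5.5]{Hara} and \cite{KKP}). Since $\chi_S$ is not constant, $S_\L$ is split, and so are its powers.

\smallskip\noindent\emph{Step 2: admissible functions.}
A vertical $w$ restricts on $\K$ to a multiple of a divisorial valuation. Let $u_1$ be a uniformiser of the latter, and let $u_2,\dots,u_m$ lift a separating transcendence basis of its residue field. Put $\theta_u=\bigwedge d\log u_i$ and write $\theta=c_w\theta_u$. Then $w(c_w)\ge w(u_1)-w(H)\ge1-w(H)$. For $\eta\in\Omega^2_{\F/\K}$ and $\sigma=f\eta^{-j}$, we put
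\[l(\eta)=\ord_w(\eta\wedge\theta_u)+1,\qquad\rho_w(\sigma)=w(f)-j\,l(\eta).\]
For $j\ge0$ we get
\begin{equation}\label{eq:rho}
\rho_w(\sigma)=\ord_w\sigma+j(w(c_w)-1)\ge\ord_w\sigma-j\,w(H).
\end{equation}

Let $x,y$ be a separating transcendence basis of $\F/\K$. Write $\eta=f\,\frac{dx}x\wedge\frac{dy}y$ with $f=\sum f_{Irs}^p\,u^Ix^ry^s$, all exponents being between $0$ and $p-1$. The trace over $\L$ is
\[T\eta=\sum_Iu^{I/p}\eta_I,\qquad\text{where}\quad\eta_I=f_{I00}\,\tfrac{dx}x\wedge\tfrac{dy}y.\]
Since $\eta_I\wedge\theta_u=\Cl(u^{-I}\eta\wedge\theta_u)$, inequality \eqref{eq:cartier} gives $w(u^{I/p})+l(\eta_I)\ge l(\eta)/p$. Hence for $\sigma\in H^0(S,(1-pj)K_S)$ we have
\begin{equation}\label{eq:trace}
T\sigma=\sum_Iu^{I/p}\sigma_I,\qquad w(u^{I/p})+\rho_w(\sigma_I)\ge\rho_w(\sigma)/p.
\end{equation}
The $\sigma_I$ belong to $H^0(S,(1-j)K_S)$, because the $u^{I/p}$ are linearly independent over $\F$.

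For $Z=(S_\L)^r$ we have $R_j=\L\otimes_\K H^0(S,-jK_S)^{\otimes r}$. We define $\rho_w(\xi)$ on this space as the supremum of $\min_i\bigl(w(c_i)+\sum_s\rho_w(\sigma_{is})\bigr)$ over all expressions $\xi=\sum_ic_i\,\sigma_{i1}\otimes\dots\otimes\sigma_{ir}$. By \eqref{eq:rho} and \eqref{eq:trace} these functions are admissible. Tensor powers of spanning sets show that $\mu((S_\L)^r)\ge r\mu(S_\L)$.

\smallskip\noindent\emph{Step 3: we have $\mu(S_\L)\ge-10h$.}
By \eqref{eq:total}, \eqref{eq:hor} and \eqref{eq:rho}, $\deg\Xi\ge-ah$. Two general members of the span of $\Xi$ have no common component, and their intersection number is $3a^2$. By Lemma~\ref{lem:ideal}, we can apply Lemma~\ref{lem:slope}\ref{slope2} with $ab/(q-1)$ tending to $10/9$. In the limit we get $-\frac{10}9h\le\frac19\mu(S_\L)$.

\smallskip\noindent\emph{Step 4: an equation of small height.}
By Lemma~\ref{lem:slope}\ref{slope1}, $H^0(S_\L,-K_S)$ has a basis of degree at least $-21h$. The twenty cubic monomials $y_i$ in this basis satisfy a single relation $\sum c_iy_i=0$, which is an equation of $S_\L$. Put $Z=(S_\L)^{19}$, and let $\Theta_i\in H^0(Z,-3K_Z)$ be the alternating sum of the tensor products of the nineteen monomials other than $y_i$. Then $\Theta_i=\pm c_i\Theta$ for a non-zero section $\Theta$, so
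\[\deg\{\Theta\}-\hgt(c)=\deg\{\Theta_1,\dots,\Theta_{20}\}\ge-57\cdot21h.\]
As $-3K_Z$ is very ample, the multiplicities of $\Theta$ are at most the absolute constant $C_1=(-3K_Z)^{38}$. Lemma~\ref{lem:slope}\ref{slope2}, applied with $b=\lfloor(q-1)/C_1\rfloor$ and $q\to\infty$, gives $\deg\{\Theta\}\le-C_1\mu(Z)\le190\,C_1h$. With \eqref{eq:height} we obtain $\hgt(\chi_S)\le C_2h$, for an absolute constant $C_2$.

\smallskip\noindent\emph{Step 5: conclusion.}
Let $D$ be the sum of the prime divisors of $P'$ whose centre on $V$ is a generic point of $\Delta$. Each of them is a pole of a coefficient of the monic polynomial $\chi_S$, so $\deg D\le\hgt(\chi_S)$.

Let $\mathcal N\subset\Omega^m_{P'/\k}$ be the saturated invertible subsheaf generated by $\theta$. The sheaf $\Omega^m_{P'/\k}$ is filtered by direct sums of sheaves $\Omega^i_{P'/\K'}$, and $H^0(\p^2,\Omega^i(-e))=0$ for $e>0$. So $\deg\mathcal N\le0$. Multiplication by $\theta$ embeds $H^0(V,(N-1)H)$ in $H^0(V,K_V+\Delta)$, and by Lemma~\ref{lem:log} these forms are sections of $\mathcal N(D)$. A basis of them has height $(N-1)h$. Therefore
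\[(N-1)h\le\deg\mathcal N(D)\le\deg D\le C_2h,\]
and $N\le C_2+1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

Let $P$ be the generic fibre, over $\K=\k(V)$. We fix a cyclic cubic extension $\K_3/\K$ that splits $P$, and a point $o\in P(\K_3)$. We choose a very ample $H$ with $K_V+H$ very ample. For some $N\ge N_0$ there is a smooth $\Delta\in|NH|$, by Bertini's theorem (\cite{Poonen} if $\k$ is finite). Let $f\in\K$ vanish to order one along each component of $\Delta$. The equation $t^2+ft+f=0$ defines a separable quadratic extension $\K_2/\K$, ramified along $\Delta$. We put $\K_6=\K_2\K_3$.

\begin{lemma}\label{lem:finite}
The group $\Gamma$ of $\k$-automorphisms of $\K$ that extend to $\K_2$ is finite.
\end{lemma}

\begin{proof}
We may assume that $\k$ is algebraically closed. The group $\Gamma$ permutes the divisorial valuations of $\K$ that ramify in $\K_2$ and whose residue field is not ruled. Exceptional divisors over $V$ are ruled \cite[Proposition 3]{Abh}, so this set is finite. It contains the components of $\Delta$, which have an effective canonical class. By Lemma~\ref{lem:log}, a subgroup of finite index of $\Gamma$ preserves $H^0(V,K_V+\Delta)$. As $K_V+\Delta$ is very ample, this subgroup lies in the linear algebraic group $\Aut(V,\Delta)$.

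If $\Aut(V,\Delta)$ were infinite, it would contain $\mathbb G_a$ or $\mathbb G_m$. We would have $\K=\K_1(t)$, where $\K_1$ is the field of invariants, and the forms in $H^0(V,K_V+\Delta)$ would have at most simple poles on $\p^1_{\K_1}$, located at $0$ and $\infty$. Their ratios would then lie in $\K_1$, which contradicts very ampleness.
\end{proof}

\begin{lemma}\label{lem:manycubics}
There is a family $(S_i)_{i\in I}$ of $N$-twisted cubic walls, with $|I|=|\K|$, which are blow-ups of $P$ at points with residue field $\K_6$ and which satisfy \ref{T3} for $G=\Bir_\k(X)$.
\end{lemma}

\begin{proof}
We choose an affine plane in $P_{\K_6}$ containing $o$, and view its $\K_6$-points as the points of an affine space $\A$ over the infinite field $\K^\Gamma$. A geometric point of $\A$ is a collection of ordered sextuples in the plane, indexed by $\Gamma$. A general cubic surface has no non-trivial automorphism \cite{DD}, and $\chi_S$ is not constant on $\mathcal H$. So the rational points of a dense open subset of $\A$ give points of degree $6$ in general position, whose blow-up $S$ satisfies
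\[\Aut_\K(S)=1\qquad\text{and}\qquad\gamma(\chi_S)\ne\chi_S\ \text{ for all }\gamma\in\Gamma\smallsetminus\{1\}.\]
We take a line $s\mapsto o+s\xi$ that meets this open subset. It gives a cubic $S_s$ for all but finitely many $s\in\K^\Gamma$.

We number the six conjugates of $o+s\xi$ so that for $s=0$ the points $p_1$, $p_2=p_4$ and $p_3=p_5$ are the three conjugates of $o$. Then $1/\lambda$ is a non-zero element of $\K_6(s)$ that vanishes at $s=0$. Hence the map $s\mapsto\chi_{S_s}$ has finite fibres. Moreover $S_s$ is $N$-twisted as soon as $s$ vanishes to high enough order along each component of $\Delta$, which holds for $|\K|$ values of $s$. Among these we select $|\K|$ values whose polynomials $\chi_{S_s}$ lie in distinct $\Gamma$-orbits.

Assume that $gS_i=S_j$. Then $g$ preserves $\K$, and its restriction $\gamma$ extends to the splitting field $\K_6$ of the $27$ lines, hence to its unique quadratic subextension $\K_2$. So $\gamma\in\Gamma$, and $\gamma(\chi_{S_i})=\chi_{S_j}$. This forces $i=j$ and $\gamma=1$, and then $g\in\Aut_\K(S_i)=1$.
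\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We apply Proposition~\ref{pro:tree} to the walls $S_i$. If a system were lying on two translates defined over distinct subfields, with integers $a$ and $a'$, Proposition~\ref{pro:twisted} would give $a<a'<a$. Together with Lemma~\ref{lem:NF}\ref{NF1} this proves \ref{T1}. Proposition~\ref{pro:twisted} and Lemma~\ref{lem:NF}\ref{NF2} give \ref{T2} with $P_0=P$.

We check \ref{T4}. Let $Y$ be the del Pezzo surface of degree $6$ obtained by blowing up $o$. Let $P^*$ and $P_i$ be the targets of the second contractions of $Y$ and of $S_i$. Both are isomorphic to $P^{\rm op}$, so there is $g_i\in\Aut(\F/\K)$ with $g_iP^*=P_i$.

Let $\Lambda\subset\K^*$ be a finite set whose ratios generate $\K$. For each of the models $P^*,Y,P,S_i$, we multiply by $\Lambda^3$ a system spanning the anticanonical linear system. We call the results $M_0,N_0,M_1,N_i$. These systems are generating, and $g_iM_0$ is a system of the same kind for $P_i$. The systems $M_1$ and $g_iM_0$ are on opposite sides of $S_i$. We consider the chain
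\[[M_0,N_0],\quad[N_0,M_1],\quad[M_1,N_i],\quad[N_i,g_iM_0].\]

To each of these segments is attached one surface $P'\in\{P^*,P,P_i\}$, on which both of its ends have degree $3$ and one of them has no base point. A point $M$ of the segment is thus divisible by $\Lambda^e$, where $e=\deg_{P'}M$. It therefore has degree at least $e$ on every two-dimensional Severi--Brauer model over a field other than $\K$. By Proposition~\ref{pro:twisted}, it lies on no wall of $\Wl$ over such a field.

Over $\K$ we have $\vol(N_0)=6$ and $\vol(N_i)=3$. By Lemma~\ref{lem:NF}\ref{NF3}, only the powers of $N_0$ and of $N_i$ can lie on a wall of $\Wl$. Those of $N_0$ do not, because $6>\frac13\cdot3^2$, and those of $N_i$ lie only on $S_i$. This gives \ref{T4}, and the first assertion.

For the second assertion, observe that $\k(B)$ has a cyclic cubic extension $\mathbf E$. This is clear if $\k$ is finite. If $\dim B>0$ the field $\k(B)$ is Hilbertian, and we specialise the quotient of $\p^1$ by $z\mapsto1/(1-z)$. The cyclic algebra $(\mathbf E(t),t)$ over $\k(B\times\p^1)=\k(B)(t)$ is not split, since the $t$-adic valuation of a norm is divisible by $3$. Its Severi--Brauer surface is birational to the surface $\mathrm{Norm}(\xi)=t$, whose function field is purely transcendental of degree $3$ over $\k(B)$. So the first assertion applies to a variety birational to $B\times\p^3$.
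\end{proof}

\section{Links associated with quartic symmetroids}\label{sec:sym}

Until \S\ref{sec:proofC}, the field $\k$ is algebraically closed, of any characteristic.

\subsection{The surface}

Let $\Phi(u)=\sum_{i=0}^3u_i\Phi_i$ be a symmetric $4\times4$ matrix of linear forms, and define the matrix $\Psi(v)$ by $\Psi(v)u=\Phi(u)v$. We put
\[\Sigma_0=\{\det\Phi=0\}\subset\p^3,\qquad\tilde\Sigma=\{(u,v)\mid\Phi(u)v=0\}\subset\p^3\times\p^3,\]
and we denote by $H$ and $J$ the hyperplane classes of the two factors. The next lemma is classical over $\C$ \cite{Cossec}. We give a proof that includes characteristic~$2$.

\begin{lemma}\label{lem:symmetroid}
For a general $\Phi$ the following hold.
\begin{enumerate}
\item\label{sym1} $\tilde\Sigma$ is a smooth K3 surface, with $H^2=J^2=4$ and $H\cdot J=6$. The classes $J$ and $3J-H$ are very ample.
\item\label{sym2} The singularities of $\Sigma_0$ are ten ordinary double points $p_0,\dots,p_9$, and $\tilde\Sigma$ is its minimal resolution. The exceptional curves $\ell_i$ satisfy $J\cdot\ell_i=1$ and $2J\sim3H-\sum\ell_i$.
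\item\label{sym3} No line of $\Sigma_0$ passes through a singular point.
\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $v$ the matrix $\Psi(v)$ is arbitrary. So for general $\Phi$, it has corank at most $1$ for all $v$, and no $v$ satisfies the four conditions ${}^tv\Phi_iv=0$. A point where $\tilde\Sigma$ is not smooth of dimension $2$ gives a vector $v'$ with $\Phi(u)v=\Phi(u)v'=0$ and ${}^tv'\Phi_iv=0$ for all $i$. Then $v'\ne v$, and these are $7+3$ independent conditions on $\Phi$, for $9$ parameters. So $\tilde\Sigma$ is a smooth K3 surface, isomorphic to the quartic $\det\Psi(v)=0$. The left kernel $v'$ of $\Psi(v)$ defines a morphism to $\p^3$, given by $3J-H$ as one sees on the adjugate matrix. It is an embedding, because the equations ${}^tv'\Phi_iv=0$ are symmetric in $v$ and $v'$.

The fibres of $\tilde\Sigma\to\Sigma_0$ are points or lines $\ell_i$, and the lines are $(-2)$-curves. The adjugate of $\Phi$ gives $2J\sim3H-\sum a_i\ell_i$, and intersecting with $\ell_i$ gives $a_i=1$. There are ten such curves, since $(3H-2J)^2=-20$.

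By this formula, a line through a node gives a curve of degree $1$ for both $H$ and $J$. Such curves in $\p^3\times\p^3$ depend on $11$ parameters. In suitable coordinates each imposes the $12$ independent conditions $\Phi_0e_0=\Phi_1e_1=\Phi_0e_1+\Phi_1e_0=0$.
\end{proof}

We fix such a $\Phi$, and put $\ell=\ell_0$. Let $\Sigma$ be the surface obtained from $\tilde\Sigma$ by contracting $\ell_1,\dots,\ell_9$, and let $\Sigma^\circ$ be its smooth locus. On $\Sigma$, the Weil divisor $A=J-H$ satisfies $2A\sim H-\ell$. By \ref{sym3}, the projection from $p_0$ is a finite double cover $\Sigma\to\p^2$ given by $|2A|$. So $A$ is ample, with $A^2=\frac12$ and $A\cdot H=2$.

The curve $\ell$ maps isomorphically onto a conic. As $\ell^2<0$, the preimage of this conic is $\ell+\ell'$ with $\ell'\ne\ell$. So the cover is separable, and its involution $\iota$ satisfies
\begin{equation}\label{eq:iota}
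\iota^*A\sim A,\qquad\iota^*H\sim2A+\ell'\sim8A-H.
\end{equation}
(The first equivalence is also visible in Lemma~\ref{lem:ring} below.) The sheaf $\Ll=\operatorname{coker}(\Phi\colon\Ol(-1)^4\to\Ol^4)$ is the divisorial sheaf of $J$ on $\Sigma_0$. Since $2A\sim H$ on $\Sigma_0$, we obtain
\begin{equation}\label{eq:L}
\Ol_{\Sigma_0}((1-2j)A)=\Ll(-1-j),\qquad H^0(\Ll(-1))=0,\qquad H^1(\Ll(-2))=0.
\end{equation}

\begin{lemma}\label{lem:ring}
The ring $R=\bigoplus_jH^0(\Sigma,jA)$ is $\k[y_0,y_1,y_2,z_0,z_1]/(F_1,F_2)$, with $\deg y_i=2$, $\deg z_i=3$, and
\[F_1=z_0^2-c_1(y),\qquad F_2=z_1^2+z_0z_1-c_2(y),\]
where $c_1,c_2$ are cubics meeting transversally at the images of $\ell_1,\dots,\ell_9$. The involution $\iota$ is given by $z_1\mapsto-z_0-z_1$.
\end{lemma}

\begin{proof}
The pencil $|J-\ell|$ has no base point. Together with $|H-\ell|$ it gives a finite morphism $\tilde\Sigma\to\p^2\times\p^1$. Its degree divides $(H-\ell)^2=2$ and $(H-\ell)(J-\ell)=3$, so it is birational onto a divisor of bidegree $(3,2)$. Both surfaces have trivial dualising sheaf, so the conductor is trivial and the morphism is an embedding.

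The three cubic coefficients of the equation have exactly nine common zeros, so they span a pencil with nine reduced base points. The equation is thus $c_1Q_2=c_2Q_1$, for two quadratic forms $Q_i(z)$ without common zero. As the double cover is separable, we may take $(Q_1,Q_2)=(z_0^2,z_1^2+z_0z_1)$. The open subset $z\ne0$ of the affine scheme $F_1=F_2=0$ is the $\mathbb G_m$-torsor over $\Sigma^\circ$ of the line bundle $(J-\ell)-(H-\ell)=A$. Its complement has codimension $2$ in a Cohen--Macaulay scheme, so both have the same regular functions.
\end{proof}

\subsection{The threefold}

Let $D=3J-H+\ell$ on $\tilde\Sigma$. We have
\[D^2=8,\qquad D\cdot H=14,\qquad D\cdot\ell=1,\qquad D\cdot\ell_i=3\quad(1\le i\le9).\]
As $D-\ell$ is very ample and $H^1(D-\ell)=0$, the linear system $|D|\simeq\p^5$ is very ample. The image $C\subset\p^3$ of a general member has degree $14$ and geometric genus $5$. It passes through $p_0$, and it is smooth outside $p_1,\dots,p_9$. At these points it has three smooth branches, whose tangent directions are distinct points of a conic and so are not coplanar. We identify $C$ with the corresponding member of $|D|$.

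Let $Y=\Proj\bigoplus I_C^{(j)}\to\p^3$ be the symbolic blow-up of $C$, and $E$ its exceptional divisor. Over a triple point this is the following well-known extraction (see \cite{PR}). In formal coordinates $C$ is the union of the three axes, and $Y$ is the toric variety obtained by cutting the positive octant into four cones with the rays $e_i+e_j$. Three cones are smooth. The central one is $\A^3/\mu_2$, with a singular point of type $\frac12(1,1,1)$, and it maps to $\A^3$ by $(\alpha,\beta,\gamma)\mapsto(\beta\gamma,\alpha\gamma,\alpha\beta)$. The fibre over the origin is made of three rational curves, which are the closures of the axes.

In the central chart, the strict transform of $\Sigma_0$ is defined by a combination of $\alpha,\beta,\gamma$ whose coefficients are units. It meets the fibre only at the singular point. At $p_0$, blowing up $C$ resolves the node, and $\ell$ becomes a fibre of $E\to C$. So the strict transform of $\Sigma_0$ is $\Sigma$.

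We write $A=-K_Y=4H-E\sim\Sigma$. This agrees with the previous notation, since on $\Sigma^\circ$ we have $4H-D-\ell\sim J-H$. Restricting to $\Sigma$ we get
\[H^3=1,\qquad H^2A=4,\qquad HA^2=2,\qquad A^3=\tfrac12.\]
By Lemma~\ref{lem:ring} we have $H^1(\Sigma,jA)=0$ for all $j$. From $H^1(Y,\Ol_Y)=0$ we deduce by induction that $H^1(Y,jA)=0$ for $j\ge0$. So $R$ is the quotient of the anticanonical ring of $Y$ by the equation $x$ of $\Sigma$. Hence $|2A|$ has no base point, and the anticanonical model is a complete intersection
\begin{equation}\label{eq:Z}
Z_C=\{F_i+xG_i(y,z)+x^2(\cdots)=0,\ i=1,2\}\subset\p(1,2,2,2,3,3).
\end{equation}
The birational morphism $f\colon Y\to Z_C$ is an isomorphism near $\Sigma$. It contracts no divisor, because the generators $H$ and $A$ of the class group are independent on $\Sigma$. As $A$ is ample over $\p^3$, the class $H+2A$ is ample and has no base point.

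\begin{proposition}\label{pro:wall}
The model $Z_C$ is a wall, with $c_{Z_C}=1/128$.
\end{proposition}

\begin{proof}
Let $M$ be a generating system with $M_Y\sim aA$. We must show that $m_w(M)<ak_w$ for all $w$ exceptional over $Y$. Let $\Theta$ be the intersection cycle of two general members. We have $A\cdot\Theta=a^2/2$ and $H\cdot\Theta=2a^2$. As $M$ is generating, $\Theta$ has a component through a general point, on which every big divisor has positive degree.

\smallskip\noindent\emph{Singular points.}
We blow up the singular point over $p_i$, with exceptional divisor $\Pi\simeq\p^2$ of normal bundle $\Ol(-2)$ and discrepancy $\frac12$. The strict transform of $\Sigma$ has class $\hat A=A-\frac12\Pi$. The restriction of $2\hat A$ to it is $H-\ell-\ell_i$, the class of a pencil without base point by Lemma~\ref{lem:ring}. So $\hat A$ is nef and $\hat A^2\not\equiv0$. The strict transform $aA-\nu\Pi$ of $M$ is big, hence
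\[0<(aA-\nu\Pi)\cdot\hat A^2=a/2-\nu.\]
It thus cuts on $\Pi$ curves of degree $2\nu<a$, and has multiplicity less than $a$ at each point of $\Pi$. By \eqref{eq:mult}, this settles all $w$ whose centre contains a singular point.

\smallskip\noindent\emph{Curves.}
Let $\Gamma$ be a curve in the smooth locus, and assume that $\nu=\mult_\Gamma M\ge a$. As $\Theta\ge\nu^2\Gamma$, we get $A\cdot\Gamma<\frac12$ and $H\cdot\Gamma<2$. These are integers, so $A\cdot\Gamma=0$ and $\Gamma$ maps isomorphically onto a line. We blow up $\Gamma$, with exceptional divisor $\Pi$; then $\Pi^3=2$. The planes through the line and the members of $|2A|$ through $\Gamma$ show that the base curves of $|H+2A-\Pi|$ are fibres of $\Pi\to\Gamma$. This class has degree $1$ on these fibres, so it is nef, and it is big. Hence
\[0<(aA-\nu\Pi)^2\cdot(H+2A-\Pi)=3a^2-3\nu^2,\]
a contradiction. So $\nu<a$, and we conclude with \eqref{eq:mult}.

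\smallskip\noindent\emph{Smooth points.}
Let the centre of $w$ be a smooth point $o$. We have $\mult_o\Theta\le(H+2A)\cdot\Theta=3a^2$. In characteristic zero, $m_w(M)\ge ak_w$ would imply $\mult_o\Theta\ge4a^2$ by the inequality of Iskovskikh--Manin and Pukhlikov \cite[\S3]{Corti}.

In characteristic $p$, let $\af$ be the base ideal, $\omega$ a local volume form, and $t=0$ a general smooth surface through $o$. By Lemma~\ref{lem:ideal}, for $q=p^e>18ai$ there is $s\in\af^{20i}$ with $t^{q-1}s\notin\mf_o^{[q]}$. So $\Cl^e(gt^{q-1}s\,\omega)=\omega$ for some regular function $g$. By \eqref{eq:cartier},
\[q(k_w+1)\ge(q-1)\,w(t)+20i\,m_w(M)+k_w+1.\]
As $w(t)\ge1$, this gives $k_w\ge\frac{20i}{q-1}m_w(M)$. In the limit $ak_w\ge\frac{10}9m_w(M)$.
\end{proof}

\subsection{The first-order neighbourhood of the surface}

\begin{lemma}\label{lem:first}
There is a dense open subset $\mathcal U\subset|D|$ such that for $C\in\mathcal U$ the following hold.
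\begin{enumerate}
\item\label{first1} $\Aut(Z_C)=1$, and $Z_C\simeq Z_{C'}$ for only finitely many $C'\in\mathcal U$.
\item\label{first2} The sequence $0\to N_{\ell'/\Sigma}\to N_{\ell'/Y}\to\Ol_{\ell'}(A)\to0$ does not split.
\end{enumerate}
\end{lemma}

\begin{proof}
The pair $(G_1,G_2)$ in \eqref{eq:Z} has a class $\epsilon(C)$, well defined up to a scalar, in
\[W=R_5^{\oplus2}\big/\bigl(R_2\,\partial_{z_0}F+R_2\,\partial_{z_1}F\bigr).\]
Here $R_5=R_2\otimes R_3$, $\partial_{z_0}F=(2z_0,z_1)$ and $\partial_{z_1}F=(0,z_0+2z_1)$. So $W=R_2\otimes W_0$ has dimension $6$, where $W_0$ has basis $(z_0,0),(z_1,0)$. In particular $\iota$ does not act on $W$ as a scalar.

We claim that $C\mapsto[\epsilon(C)]$ is the restriction of an isomorphism $|D|\to\p(W)$. The normal sequence of $\Sigma^\circ$ in $\p(2,2,2,3,3)$ gives a linear map
\[\delta\colon W\to H^1(\Sigma^\circ,T_\Sigma(-A)),\]
which sends $\epsilon(C)$ to the class of the normal sequence of $\Sigma^\circ$ in $Y$. Let $U=\Sigma^\circ\smallsetminus\ell$ be the smooth locus of $\Sigma_0$. The normal sequence of $U$ in $\p^3$ gives a linear map
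\[\partial\colon H^0(\tilde\Sigma,D)\subset H^0(U,4H-A)\to H^1(U,T_\Sigma(-A)).\]
The morphism $Y\to\p^3$ acts on the normal bundles of $U$ as multiplication by the equation $s_C$ of $C$. So $\delta(\epsilon(C))|_U$ is a non-zero multiple of $\partial(s_C)$. By \eqref{eq:L} and the Euler sequence, $H^0(\Sigma_0,T_{\p^3}\otimes\Ll(-2))=0$, so $\partial$ is injective. Its image has dimension $6$ and is contained in $\delta(W)|_U$. This proves the claim.

Let $\Gamma$ be the group of graded automorphisms of $R$, modulo the torus of the grading. It acts on $\p^2$ preserving the nine points $c_1=c_2=0$, with kernel $\{1,\iota\}$. So $\Gamma$ is finite. It acts faithfully on $\p(W)$, since an element that is scalar on $R_2\otimes W_0$ is scalar on $R_2$, and $\iota$ is not scalar.

An isomorphism $Z_C\to Z_{C'}$ preserves the unique anticanonical divisor $\Sigma$. It induces an element of $\Gamma$ that sends $[\epsilon(C)]$ to $[\epsilon(C')]$. This gives the finiteness in \ref{first1}, and shows that for general $C$ an automorphism of $Z_C$ is the identity on $\Sigma$. It then preserves the class $H$, so it comes from an automorphism of $\p^3$ that fixes $\Sigma_0$ pointwise, and it is trivial.

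The extension class in \ref{first2} is the image of $\epsilon(C)$ by the linear map $W\to H^1(N_{\ell'/\Sigma}(-A))$ induced by $\delta$. The analogous map for $\ell$ is non-zero: since $\ell$ is a fibre of $E$, we have $N_{\ell/Y}=\Ol\oplus\Ol(-1)$, whereas $N_{\ell/\Sigma}=\Ol(-2)$. The two maps are exchanged by $\iota$. So the first one is also non-zero, and \ref{first2} holds for general $C$.
\end{proof}

\subsection{The other side of the link}

\begin{proposition}\label{pro:link}
Let $C\in\mathcal U$, and put $H'=8A-H=31H-8E$. Then $|H'|$ has no base point on $\Sigma$, has no fixed component, and defines a birational map $g_C\colon\p^3\dashrightarrow\p^3$.
\end{proposition}

\begin{proof}
\emph{Step 1: restriction to $\Sigma$.}
By \eqref{eq:iota}, $(H'-jA)|_\Sigma\sim\iota^*(H-jA)$. For $j=0$ this class has four independent sections and no base point. For odd $j\ge1$ it has no section by \eqref{eq:L}, and for $j\ge4$ it has none because $(H-jA)\cdot H<0$. For $j=2$ its only effective member is $\ell'$. A divisor of $Y$ cutting out $\ell'$ on $\Sigma$ would split the sequence in Lemma~\ref{lem:first}\ref{first2}. It follows that $H^0(Y,H'-A)=0$, so $H^0(Y,H')$ injects into $H^0(\Sigma,H')=\k^4$.

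Assume that this injection is onto. Then the base locus of $|H'|$ is disjoint from $\Sigma$, so it contains no divisor. The map $g_C$ sends $\Sigma$ birationally onto a quartic surface. It is dominant, since otherwise it would give a rational retraction of $Y$ onto $\Sigma$, and hence a non-zero regular $2$-form on $\p^3$.

\smallskip\noindent\emph{Step 2: the case $\k=\C$.}
The threefold $Z=Z_C$ is terminal, and Gorenstein outside $\Sigma$. So the curves contracted by $f$ lie over hypersurface double points. Let $f^+\colon Y^+\to Z$ be the flop, on which $H'$ is relatively ample. It is obtained by composing $f$ with local involutions that act as $-1$ on the local class groups \cite[Theorem 6.14 and its proof]{KM}. Thus, analytically locally over $Z$, the pairs $(Y^+,H')$ and $(Y,H)$ are isomorphic.

We view all varieties as orbifolds at the quotient points, and write $\p=\p(1,2,2,2,3,3)$. Since $f$ is small, the Jacobian matrix of \eqref{eq:Z} gives an exact sequence
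\[0\to T_Y\to f^*T_\p\to\Ol_Y(6A)^{\oplus2}\to\Jl\to0.\]
The sheaf $\Jl$ is supported on the exceptional curves. It is a quotient of $\Ol_Y$, because the Jacobian matrix has rank $1$ at a hypersurface singularity. The total Chern class of $T_\p-2\Ol(6A)$ is
\[\frac{(1+A)(1+2A)^3(1+3A)^2}{(1+6A)^2}=1+A+21A^2-97A^3.\]
A general member of $|H|$ is a plane blown up at $14$ points, which gives $c_2(Y)\cdot H=17+3=20$. The topological Euler characteristic of $Y$ is $4+(-8-27)+9\cdot3=-4$, so the orbifold class $c_3(Y)$ has degree $-4-\frac92$. Hence
\[\ch_2(\Jl)\cdot H=(21A^2-c_2(Y))\cdot H=22,\qquad\ch_3(\Jl)=\tfrac12\bigl(-\tfrac{17}2+\tfrac{97}2\bigr)=20,\]
and $\chi(\Jl(-H))=-2$. Near the exceptional curves, $\Ol_Y(H')$ surjects onto $\Jl(-H)$. So $R^1f_*\Ol_Y(H')$ has length at least $2$.

We have $H'^3=-33$, $H'^2A=4$ and $H'A^2=2$. Since $\ch_2(\Jl)\cdot H'=-22$, we get $c_2(Y)\cdot H'=42+22=64$. The Riemann--Roch formula for the Cartier divisor $H'$,
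\[\chi(H')=1+\tfrac1{12}\bigl(2H'^3+3H'^2A+H'A^2+c_2\cdot H'\bigr),\]
gives $\chi(Y,H')=2$. Therefore $\chi(Z,H')\ge4$.

By Kawamata--Viehweg vanishing, $H^1(\Sigma,H'+jA)=0$ for $j\ge1$. So $H^2(Z,H')$ injects into $H^2(Z,H'+jA)$ for all $j\ge0$, and is zero. Thus $h^0(Z,H')\ge\chi(Z,H')\ge4$. By Step~1 both are equal to $4$, and $g_C$ is dominant.

The base curves of $|H'|$ on $Y^+$ are disjoint from $\Sigma$, so they are contracted by $f^+$. Hence $H'$ is nef on $Y^+$, and the topological degree of $g_C$ is at most $(H')^3_{Y^+}$. By the local isomorphism above, the analogue $\Jl^+$ of $\Jl$ satisfies $\ch_2(\Jl^+)\cdot H'=22$, so $c_2(Y^+)\cdot H'=42-22=20$. By relative vanishing $\chi(Y^+,H')=\chi(Z,H')=4$. The numbers $H'^2A$ and $H'A^2$ are computed on $\Sigma$, so they are unchanged. Riemann--Roch on $Y^+$ now gives $(H')^3_{Y^+}=1$, so $g_C$ is birational.

\smallskip\noindent\emph{Step 3: specialisation.}
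We choose coordinates such that $p_0=[1:0:0:0]$ and the last two rows of $\Phi_0$ vanish. The pairs $(\Phi,C)$ are then parametrised by an open subset of a $\p^5$-bundle over an open subset of an affine space over $\Z$. This scheme is integral, and its function field embeds in $\C$, so Step~2 applies to the generic pair. The given pair is a specialisation of the generic one along a discrete valuation ring, after extending~$\k$.

The limit in the Grassmannian of the spaces $H^0(Y,H')$ is a $4$-dimensional space of forms of degree $31$, with multiplicity at least $8$ along $C$. By Step~1 it is the whole of $H^0(Y,H')$, and $g_C$ is dominant. Finally, a dominant limit of birational maps is birational. Indeed, if we scale the inverse to have integral coefficients and non-zero reduction, this reduction is a left inverse of the limit.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:C} and~\ref{thm:A}}\label{sec:proofC}

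\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $\k$ be an infinite field. In the normal form of Step~3 above, the matrices $\Phi$ satisfying Lemma~\ref{lem:symmetroid} contain a dense open subset of an affine space. So we can choose $\Phi$ over $\k$, with $p_0$ rational. The linear system $|D|$ is defined over $\k$, and so is $g_C$ for each $\k$-point $C$ of $\mathcal U$. By Lemma~\ref{lem:first}\ref{first1}, there is a set $I$ of $|\k|$ such points for which the $Z_C$ are pairwise non-isomorphic over~$\overline\k$.

We apply Proposition~\ref{pro:tree} over $\overline\k$, to the subgroup $G=\Bir_\k(\p^3)$ and the walls $Z_C$, $C\in I$, of Proposition~\ref{pro:wall}. Conditions \ref{T1} and \ref{T2} follow from Lemma~\ref{lem:NF}, and \ref{T3} from Lemma~\ref{lem:first}\ref{first1}.

Let $M_0$, $N$ and $M'$ be systems spanning $|H|$, $|6A|$ and $|H'|$, where $M'$ is the pull-back of $M_0$ by $g_C$. The system $N$ is generating by \eqref{eq:Z}, and lies on $Z_C$. We have $b_{Z_C}(M_0)=1$ and $b_{Z_C}(M')=-1$. The degree of $N$ is $6AH^2=24$ on the source of $g_C$. It is also $24$ on the target, because $g_C$ is a morphism near $\Sigma$, and so the preimage of a general line meets $\Sigma$ in four points. Moreover $\vol(N)=108=24^3/128$. By Lemma~\ref{lem:NF}\ref{NF3}, the segments $[M_0,N]$ and $[N,M']$ meet $\Wl$ only at the powers of $N$. This gives \ref{T4}.
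\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
If $n\ge4$ or if $\k$ is finite, we apply Theorem~\ref{thm:B} to $\p^{n-3}\times\p^3$. If $n=3$ and $\k$ is infinite, we apply Theorem~\ref{thm:C}. The last assertion holds because a Cremona transformation is given by finitely many coefficients, and a free group of infinite rank surjects onto every group of at most that cardinality.
\end{proof}

\section{Complements}\label{sec:complements}

In this section $\k$ is any field and $n\ge3$.

\subsection{Elements of finite order}

\begin{corollary}
The elements of finite order of $\Bir_\k(\p^n)$, together with any subset of cardinality smaller than $|\Bir_\k(\p^n)|$, lie in the kernel of a surjective homomorphism to $\Z$.
\end{corollary}

\begin{proof}
The abelianisation of $F$ is a free abelian quotient of rank $|\Bir_\k(\p^n)|$. The elements of finite order have trivial image in it, and the image of the given subset involves fewer basis vectors than this rank. We project onto one of the remaining coordinates.
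\end{proof}

\subsection{Hopfian property}

\begin{corollary}
For each variety $X$ over $\k$, the group $\Bir_\k(X)$ is a quotient of $\Bir_\k(\p^n)$ by a non-trivial normal subgroup. In particular $\Bir_\k(\p^n)$ is not hopfian.
\end{corollary}

\begin{proof}
The group $\Bir_\k(X)$ has cardinality at most $\max\{|\k|,\aleph_0\}$, so it is a quotient of $F$. The kernel of $\Bir_\k(\p^n)\to F$ contains all involutions.
\end{proof}

For $\k=\C$ and $n\ge4$, this is \cite[Corollary B]{BSY}.

\end{document}
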